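\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\Ana}{{\mathcal A}_{\mathrm{na}}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\begin{document}

\title[Measure equivalence and fully irreducible monodromies]{Cost, measure equivalence, and fully irreducible monodromies}
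\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a free-by-cyclic group with fully irreducible monodromy. We prove that in any group that measurably embeds in $G$, every nonamenable subgroup of cost one is co-amenable. As an application, having fully irreducible monodromy is a measure equivalence invariant of hyperbolic free-by-cyclic groups. It was previously known to be a commensurability invariant. We also show that hyperbolic free-by-cyclic groups fall into infinitely many measure equivalence classes.
\end{abstract}

\maketitle

\section{Introduction}

Let $G=F\rtimes_\phi\Z$, where $F$ is free of finite rank at least $2$. The monodromy $\phi\in\Out(F)$ is \emph{fully irreducible} if no positive power of it fixes the conjugacy class of a proper nontrivial free factor. It is \emph{atoroidal} if no positive power fixes a nontrivial conjugacy class, which happens exactly when $G$ is hyperbolic \cite{Bri}. Dowdall, Kapovich and Leininger \cite[Theorem 1.2]{DKL2} proved that, for hyperbolic $G$, full irreducibility is shared by all splittings of $G$ in one component of the BNS-invariant. They asked whether the restriction to one component is needed. Mutanguha \cite{Mut} showed that it is not, and that being atoroidal and fully irreducible is a commensurability invariant of $G$.

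In this paper we replace commensurability by measure equivalence. A countable group $H$ \emph{measurably embeds} in $G$, written $H\preceq G$, if $G\times H$ has a measure preserving action on a nonzero standard $\sigma$--finite measure space $\Omega$, called a \emph{coupling}, on which each factor acts freely with a Borel fundamental domain, that of $G$ having finite measure. If both fundamental domains have finite measure, then $G$ and $H$ are \emph{measure equivalent}. Subgroups measurably embed. Commensurable groups, lattices in the same locally compact second countable group, and groups with orbit equivalent free probability measure preserving (pmp) actions are measure equivalent; see \cite{Fur}. Recall also that $K\le H$ is \emph{co-amenable} if $H/K$ has an $H$--invariant mean. The notion of cost is reviewed in \S\ref{S:cost}.

\begin{theorem}\label{T:coamenable}
Let $G=F\rtimes_\phi\Z$ with $\phi$ fully irreducible, and let $H$ be a countable group that measurably embeds in $G$. Then every nonamenable subgroup of $H$ of cost one is co-amenable in $H$.
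\end{theorem}

Our main application is the following.

\begin{theorem}\label{T:ME}
Let $G=F\rtimes_\phi\Z$ and $H=F'\rtimes_\psi\Z$ be hyperbolic free-by-cyclic groups. If $G$ and $H$ are measure equivalent, then $\phi$ is fully irreducible if and only if $\psi$ is. More generally, if $H\preceq G$ and $\phi$ is fully irreducible, then so is $\psi$.
\end{theorem}

No integrability condition is placed on the coupling. The case $G\cong H$ contains \cite[Theorem 1.2]{DKL2}, and the commensurable case is Mutanguha's theorem for automorphisms. (His theorem also covers nonsurjective endomorphisms, which we do not treat.) Mutanguha conjectured that being atoroidal and fully irreducible is a quasi-isometry invariant. We do not settle this conjecture, but we obtain it for groups with a common model geometry.

\begin{corollary}\label{C:model}
Suppose that $F\rtimes_\phi\Z$ and $F'\rtimes_\psi\Z$ act properly and cocompactly by isometries on the same proper geodesic metric space. Then $\phi$ is atoroidal and fully irreducible if and only if $\psi$ is.
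\end{corollary}

\begin{proof}
The two groups are quasi-isometric, so if one is hyperbolic then both are. Being torsion-free, they act faithfully, and so they are uniform lattices in the isometry group of the space. Hence they are measure equivalent, and Theorem~\ref{T:ME} applies.
\end{proof}

Hyperbolicity cannot be dropped from Theorem~\ref{T:ME}. The mapping tori of pseudo-Anosov maps of a once-punctured and a twice-punctured surface both give lattices in $\mathrm{PSL}_2(\mathbb C)$, yet only the first monodromy is fully irreducible. Indeed, the fundamental groups of all finite volume hyperbolic $3$--manifolds lie in a single measure equivalence class. Hyperbolic free-by-cyclic groups behave differently, even though all of them have cost one and vanishing $\ell^2$--Betti numbers.

\begin{theorem}\label{T:infinite}
There are hyperbolic free-by-cyclic groups $G_1<G_2<\cdots$ such that $G_{d+1}$ does not measurably embed in $G_d$ for any $d$. In particular, no two of these groups are measure equivalent.
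\end{theorem}

The proof in \cite{DKL2} compares two cross sections of a single semi-flow. The proof in \cite{Mut} uses the work of Feighn and Handel \cite{FH} to show that, when $\phi$ is atoroidal and fully irreducible, every finitely generated noncyclic subgroup of $G$ of Euler characteristic zero has finite index. Theorem~\ref{T:coamenable} is modeled on this statement. However, a coupling does not turn a subgroup $K\le H$ into a subgroup of $G$. It only provides a measure space $\Sigma=\Omega/K$, usually of infinite measure, in the role of a coset space.

We regard $\Sigma$ as a measured covering space of a $2$--complex $X$ with fundamental group $G$. From the cost hypothesis we build finite measure $2$--complexes, immersed in this cover, which all contain a fixed nonamenable graph and whose Euler characteristics tend to zero. The complex $X$ is chosen so that this forces lines in one fiber of the immersed complex to persist to the neighboring fibers, except near a set of small measure. The occurrences of a long segment of an attracting lamination then form an almost invariant subset of $\Sigma$, and this gives co-amenability.

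Several ingredients are borrowed. The folding is a measured form of Stallings folding \cite{Sta}, as used for mapping tori in \cite{FH} and for $2$--complexes by Louder and Wilton \cite{LW}. Euler characteristics of finite complexes immersed in mapping tori were studied by Abdenbi and Wise \cite{AW}, and our count uses ascending and descending links in the manner of \cite{BB}. As in \cite{DKL2}, full irreducibility enters through a theorem of Bestvina, Feighn and Handel \cite[Proposition 2.4]{BFH1}. We also use the weak attraction theory of Handel and Mosher \cite{HM} and Gaboriau's work on cost and dimension \cite{Gab1,Gab2}.

Dowdall, Guerch, Gupta, Mutanguha and Uyanik \cite{DGGMU} recently showed that the \emph{depth} of $\phi$, the length of a longest chain of attracting laminations, is a commensurability invariant of $G$. The groups in Theorem~\ref{T:infinite} are built by nesting laminations in a particular way, which suggests:

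\begin{question}
Is depth a measure equivalence invariant of hyperbolic free-by-cyclic groups?
\end{question}

\section{Actions of cost one}\label{S:cost}

A \emph{$G$--space} is a standard $\sigma$--finite measure space $(\Sigma,m)$ with a measure preserving action of $G$. All sets and maps are Borel, and null sets are discarded without comment. We call $\Sigma$ \emph{hyperfinite} if its orbit relation is. Hyperfiniteness passes to subrelations, increasing unions, stably isomorphic relations, and extensions by $\Z$, and a group with a hyperfinite free pmp action is amenable \cite{CFW,KM}.

Let $\RR$ be a measure preserving countable equivalence relation on a set $U$ of finite measure. Its \emph{cost} is the infimum of the edge measure $\frac12\int_U\deg\,dm$ over all graphs on $U$ whose components are the $\RR$--classes. We do not normalize $m$. A group has \emph{cost one} if it has a free pmp action of cost $1$. We use the following facts from \cite{Gab1}; see also \cite{KM}.
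\begin{itemize}
\item[(C1)] Cost is additive over invariant subsets, and is at least $m(U)$ if all classes are infinite.
\item[(C2)] If $U'\subset U$ meets every class, then $\cost(\RR)-m(U)=\cost(\RR|_{U'})-m(U')$.
\item[(C3)] The cost of a pmp action is at most the cost of any of its free factors.
\item[(C4)] A forest on $U$ with infinite components generates a hyperfinite relation if and only if its edge measure equals $m(U)$.
\end{itemize}

\begin{lemma}\label{L:subtorus}
Let $H=F'\rtimes_\psi\Z$, and let $A\le F'$ be a finitely generated subgroup of rank $r\ge2$ and infinite index that is normalized by some $s\in H\setminus F'$. Then $K=\langle A,s\rangle$ is nonamenable, has cost one, and is not co-amenable in $H$.
\end{lemma}

\begin{proof}
The group $K=A\rtimes\langle s\rangle$ is nonamenable. Take a free pmp action of $K$ that factors onto $K/\langle A,s^n\rangle$ for every $n\geq 1$. The fiber over the trivial coset has measure $1/n$ and meets every orbit, and the orbit relation on it is generated by $r+1$ transformations. By (C2) the cost of the action is at most $1+r/n$ for every $n$.

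The group $F'$ has finitely many orbits on $H/K$, and its stabilizers are finitely generated of infinite index. Each Schreier graph therefore consists of a finite graph with at least one branch of the Cayley tree of $F'$ attached. Such a graph has positive Cheeger constant, so $H/K$ has no $F'$--invariant mean.
\end{proof}

\begin{defn}
A $G$--space $\Sigma$ with orbit relation $\RR$ has \emph{cost one} if $\cost(\RR|_U)\le m(U)$ for every $U\subset\Sigma$ of finite measure. It is \emph{narrow} if there are sets $U,E_1,E_2,\ldots$ of finite measure such that
\[
\liminf_{n\to\infty} m(E_n\cap U)>0\qquad\text{and}\qquad \lim_{n\to\infty} m(gE_n\sd E_n)=0\quad\text{for all }g\in G.
\]
\end{defn}

Note that $m(gE_n\sd E_n)$ is not divided by $m(E_n)$. This, together with the fixed set $U$, is what lets narrowness pass through an arbitrary coupling.

\begin{proposition}\label{P:coupling}
Suppose that $H\preceq G$ and that $K\le H$ is nonamenable of cost one. The coupling $\Omega$ can be chosen so that the $G$--space $\Sigma=\Omega/K$ is free, has cost one, and is not hyperfinite. If $\Sigma$ is narrow, then $K$ is co-amenable in $H$.
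\end{proposition}

\begin{proof}
Co-induce a free pmp $K$--action of cost $1$ to $H$, and take the product with a free pmp $H$--action. Multiply any coupling by this space, with $G$ acting trivially on the new factor, and call the result $\Omega$. Then $G\times H$ acts freely on $\Omega$, so $G$ acts freely on $\Sigma$ and $K$ acts freely on $\Omega/G$. By (C3), the cost of the latter action is $m(\Omega/G)$.

Identify $\Omega/G$ with a fundamental domain $D$ for $G$, and $\Sigma$ with one for $K$. The two orbit relations are the restrictions to $D$ and $\Sigma$ of the orbit relation $\RR$ of $G\times K$. Since $K$ is nonamenable, neither is hyperfinite. Given $U\subset\Sigma$ of finite measure, let $D'$ be the part of $D$ in the $\RR$--saturation of $U$. Applying (C2) twice to $\RR|_{U\cup D'}$, and then (C1), gives
\[ \cost(\RR|_U)-m(U)=\cost(\RR|_{D'})-m(D')=0. \]

Now suppose that $U$ and $E_n$ witness narrowness, and let $\widetilde E_n\subset\Omega$ be the preimage of $E_n$. Put
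\[ S_n(\omega)=\{hK\in H/K : h^{-1}\omega\in\widetilde E_n\}, \]
so that $S_n(h\omega)=hS_n(\omega)$. If $Y$ is a fundamental domain for $H$, then
\[
\int_Y\#S_n(\omega)\,d\omega=m(E_n),\qquad \int_Y\#\big(S_n(g\omega)\sd S_n(\omega)\big)\,d\omega=m(g^{-1}E_n\sd E_n).
\]
So $S_n(\omega)$ is finite. For fixed $g$, the $H$--invariant set $\{\omega: S_n(g\omega)\ne S_n(\omega)\}$ meets $Y$, and hence meets any given set of finite measure, in measure tending to $0$.

Let $D_n=\{\omega\in D:S_n(\omega)\neq\emptyset\}$. If $m(D_n)\to0$ along a subsequence, then along it $m(\widetilde E_n\cap gD)\to0$ for every $g$, and so $m(E_n\cap U)\to0$. Thus $\liminf m(D_n)>0$. Define
\[ \mu_n=\int_{D_n}\frac{1_{S_n(\omega)}}{\#S_n(\omega)}\,d\omega\in\ell^1(H/K),\qquad\text{so that}\quad \|\mu_n\|_1=m(D_n). \]
An element $h\in H$ acts on $D$ by the measure preserving map $h\cdot\omega=g_\omega h\omega$, where $g_\omega\in G$ is determined by $h\cdot\omega\in D$. Outside a set of arbitrarily small measure, $g_\omega$ takes finitely many values. Hence $S_n(h\cdot\omega)=hS_n(\omega)$ off a subset of $D$ whose measure tends to $0$, and $\|h\mu_n-\mu_n\|_1\to0$. Any weak$^*$ accumulation point of $\mu_n/\|\mu_n\|_1$ is an invariant mean.
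\end{proof}

Theorems~\ref{T:coamenable} and \ref{T:ME} now come down to the following statement, which is proved in \S\ref{S:iwip}.

\begin{theorem}\label{T:tech}
Let $G=F\rtimes_\phi\Z$ with $\phi$ fully irreducible. Every free $G$--space of cost one is hyperfinite or narrow.
\end{theorem}

\begin{proof}[Proof of Theorems~\ref{T:coamenable} and \ref{T:ME} from Theorem~\ref{T:tech}]
Theorem~\ref{T:coamenable} follows from Proposition~\ref{P:coupling}. For Theorem~\ref{T:ME}, suppose that $H\preceq G$ and that $\phi$ is fully irreducible but $\psi$ is not. Then some $s\in H\setminus F'$ normalizes a proper nontrivial free factor $A$ of $F'$. As $\psi$ is atoroidal, $A$ has rank at least $2$. Lemma~\ref{L:subtorus} now contradicts Theorem~\ref{T:coamenable}.
\end{proof}

\section{Measured $2$--complexes and free-by-cyclic groups}\label{S:complexes}

In \S\S\ref{S:complexes}--\ref{S:sets}, the monodromy $\phi$ of $G=F\rtimes_\phi\Z$ is arbitrary and $\Sigma$ is a free $G$--space.

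\subsection{The complex $X$}
Fix a basis of $F$ and let $R$ be the corresponding rose. Each Nielsen generator of $\Out(F)$ is represented by a diagram $R\leftarrow\Gamma\to R$, where $\Gamma$ is a finite graph without valence $1$ vertices and each arrow collapses a maximal tree. Factor $\phi$ into $k\geq 1$ such generators, and glue the $k$ cylinders $\Gamma\times[0,1]$ cyclically between $k$ copies of $R$ using these arrows. We obtain a finite $2$--complex $X$ with $\pi_1(X)=G$, in which a distinguished rose $R_0$ carries $F$ with its basis. It is a relative of the complexes in \cite{Gau,DKL1}.

The edges of the roses are \emph{horizontal}. The \emph{vertical} edges and the $2$--cells are the products of $[0,1]$ with the vertices and the edges of the graphs $\Gamma$. The reason for using $X$ is that \emph{each horizontal edge lies in exactly two $2$--cells, one above it and one below it}.

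The universal cover $\widetilde X$ contains horizontal trees $T_i$, $i\in\Z$, where $T_0$ is the Cayley tree of $F$, with base vertex $o$. Halfway between them are trees $T_{i+1/2}$, with maps $T_i\leftarrow T_{i+1/2}\to T_{i+1}$ that collapse disjoint subtrees of bounded size. These maps identify the boundaries of all the trees with $\partial F$, and the resulting action of $G$ on $\partial F$ is the one induced by conjugation. Every $2$--cell of $\widetilde X$ has embedded boundary.

Every finite subcomplex of $\widetilde X$ lies in a finite contractible one. To see this, start with a large finite subtree of $T_0$, alternately take full preimages and images for finitely many steps upward and downward, and form the union of the mapping cylinders.

A \emph{line} $\ell$ is an unordered pair of distinct points of $\partial F$. We write $\ell_j$ for the geodesic in $T_j$ joining them; the collapse maps send $\ell_{i\pm1/2}$ onto $\ell_i$. A \emph{segment} is a finite embedded edge path $\gamma$ of positive length in some $T_i$ with $i\in\Z$. The sets
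\[ N(\gamma)=\{\ell:\gamma\subset\ell_i\} \]
are compact and open in the space of lines, and those with $\gamma\subset\ell_0$ form a neighborhood basis at $\ell$.

\subsection{Measured complexes}
Let $\XX=(\Sigma\times\widetilde X)/G$ and write $[z,x]=[gz,gx]$ for its points. It is a disjoint union of copies $[z,\widetilde X]$ of $\widetilde X$, one for each orbit in $\Sigma$, which we call \emph{sheets}. The cells of $\XX$ over any given cell of $X$ form a copy of $\Sigma$, so sets of cells of $\XX$ have a measure. We identify $z\in\Sigma$ with the vertex $[z,o]$.

A \emph{measured complex} is a $2$--complex $W$, with a standard Borel structure on its cells, together with a combinatorial map $p\colon W\to\XX$ whose fibers have bounded cardinality. A set $S$ of cells of $W$ has measure $|S|=\int\#(S\cap p^{-1}(c))\,dc$, and we require the total measure to be finite. We write $W^j$ for the set of $j$--cells and put $\chi(W)=|W^0|-|W^1|+|W^2|$. We call $W$ \emph{immersed} if $p$ is injective on the set of cells containing any given vertex.

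We use von Neumann dimension as in \cite{Gab2}. For a set $S$ of cells, $\ell^2(S)$ denotes the field of Hilbert spaces that assigns to each sheet the square summable functions on the cells of $S$ over that sheet. A measurable field $Z$ of closed subspaces, with orthogonal projections $P_Z$, has dimension
\[ \dim Z=\int_S\langle P_Z\delta_c,\delta_c\rangle\,dc. \]
Thus $\dim\ell^2(S)=|S|$, and only the zero field has dimension $0$. The \emph{rank} $\rk$ of a bounded measurable field of operators is the dimension of the closure of its image. The rank--nullity formula holds, and adjoint operators have equal rank.

Let $\partial_j\colon\ell^2(W^j)\to\ell^2(W^{j-1})$ be the boundary operators, and set
\[ Z_1(W)=\ker\partial_1,\qquad b(W)=\dim Z_1(W)-\rk\partial_2. \]
Since $\rk\partial_1\le|W^0|$ and $\rk\partial_2\le|W^2|$, we have
\begin{equation}\label{E:chi}
-\chi(W)\le b(W).
\end{equation}
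If all components of $W$ are infinite, then $\partial_1^*$ is injective, and therefore
\begin{equation}\label{E:infinite}
\dim Z_1(W)=|W^1|-|W^0|,\qquad b(W)=\dim\ker\partial_2^*-|W^0|.
\end{equation}

\subsection{Thick graphs}
The part of $\XX$ over $R_0$ is a forest on $\Sigma$ whose components are the $F$--orbits and whose edges are labeled by the basis of $F$.

\begin{defn}
A \emph{thick graph} is a subgraph $\Theta$ of this forest, of finite positive measure and without isolated vertices, each of whose edges lies in the support of a square summable $1$--cycle of $\Theta$. The last condition says that
\[ \kappa(e)=\langle P_{Z_1(\Theta)}\delta_e,\delta_e\rangle>0\quad\text{for all }e\in\Theta^1. \]
\end{defn}

Each component of a thick graph is a tree without valence $1$ vertices, and it is not a line. If a finite measure subgraph of the forest has $Z_1\neq0$, then the union of the supports of its square summable cycles is thick.

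\begin{lemma}\label{L:thick}
Let $A\le F$ be generated by a subset of the basis, and let $\Sigma'\subset\Sigma$ be $A$--invariant. The $A$--space $\Sigma'$ fails to be hyperfinite if and only if some thick graph has all its vertices in $\Sigma'$ and all its labels in $A$. In particular, if the $G$--space $\Sigma$ is not hyperfinite, then a thick graph exists.
\end{lemma}

\begin{proof}
By (C4) and \eqref{E:infinite}, applied to the infinite components, a finite measure subforest is hyperfinite if and only if it has $Z_1=0$. The orbit relation of $A$ on $\Sigma'$ is an increasing union of relations generated by finite measure subforests, which gives the first statement. For the second, the $F$--space $\Sigma$ is not hyperfinite, because $G/F\cong\Z$.
\end{proof}

\section{Folding and collapsing}\label{S:folding}

Throughout this section $\Sigma$ has cost one and $\Theta$ is a fixed thick graph. A measured complex \emph{contains} $\Theta$ if it comes with a subgraph that $p$ maps isomorphically onto $\Theta$.

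\begin{proposition}\label{P:fold}
For every $\epsilon>0$ there is an immersed measured complex $W$ containing $\Theta$ with $b(W)\le\epsilon$.
\end{proposition}

\begin{proof}
Let $U=\Theta^0\subset\Sigma$. Choose a graph on $U$ of edge measure at most $|U|+\epsilon/2$ that generates the restricted orbit relation. Let $\Psi_n$ consist of those of its edges whose endpoints are at distance at most $n$ in the $1$--skeleton of $\XX$. For large $n$, the edges of $\Theta$ whose endpoints are not joined by a $\Psi_n$--path of length at most $n$ have measure less than $\epsilon/2$. Fix such an $n$ and add these edges to $\Psi_n$. We obtain a set of edges $\Psi$ on $U$ with the following properties:
\begin{itemize}
\item $|\Psi|\le|U|+\epsilon$;
\item the ends of each edge $\{u,u'\}$ of $\Psi$ are joined by a path $\sigma_{uu'}$ in $\XX$ of length at most $n$;
\item the ends of each edge of $\Theta$ are joined by a $\Psi$--path of length at most $n$.
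\end{itemize}

Let $C\subset\widetilde X$ be a finite contractible subcomplex containing all edge paths of length $n^2$ from $o$. For $u\in U$ let $C_u=[u,C]$, and let $W'$ be the disjoint union of the $C_u$. This is a measured complex, and we write its vertices as pairs $(u,v)$ with $v\in C_u$. Let $\sim$ be the smallest equivalence relation on these vertices such that
\begin{enumerate}
\item[(a)] $(u,u')\sim(u',u')$ whenever $\{u,u'\}\in\Psi$, and
\item[(b)] if two oriented edges have equivalent initial vertices and the same image in $\XX$, then their terminal vertices are equivalent.
\end{enumerate}
Equivalent vertices have the same image in $\XX$. So $\sim$ has finite classes, and it is Borel, being obtained in countably many Borel steps. Identify two cells of $W'$ if they have the same image in $\XX$ and have a pair of equivalent vertices; by (b), all their corresponding vertices are then equivalent. The quotient $W$ is an immersed measured complex. Let $\bar u\in W^0$ be the class of $(u,u)$, and let $\bar U=\{\bar u:u\in U\}$.

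We check that $W$ contains $\Theta$. By (a), each $\sigma_{uu'}$ lifts to a path in $W$ from $\bar u$ to $\bar u'$. Let $e$ be an edge of $\Theta$ from $u$ to $u'$. Concatenating at most $n$ such lifts gives a path from $\bar u$ to $\bar u'$ whose projection lies in $C_u$. Lifts to $W$ with a given initial vertex are unique, so this path ends at the class of $(u,u')$. Hence the copy of $e$ in $C_u$ joins $\bar u$ to $\bar u'$ in $W$, as required. Every component of $W$ meets $\bar U$, so every component is infinite.

For each vertex outside $\bar U$, choose a path in $W$ from it to $\bar U$ of length at most the diameter of $C$. Integration along the lifts of the $\sigma_{uu'}$ and along these paths defines a bounded operator
\[ I\colon\ker\partial_2^*\to\ell^2(\Psi)\oplus\ell^2(W^0\setminus\bar U). \]
We claim that $I$ is injective. Let $\alpha$ be a cocycle with $I\alpha=0$. Since $C$ is contractible, the pullback of $\alpha$ to $W'$ is the coboundary of a function $f$ with $f(u,u)=0$ for all $u$. Consider the equivalence relation on vertices of $W'$ given by ``$a\sim a'$ and $f(a)=f(a')$''. It satisfies (a), because $f(u,u')$ is the integral of $\alpha$ along the lift of $\sigma_{uu'}$. It satisfies (b), because the two edges in (b) become the same edge of $W$. By minimality it equals $\sim$, so $f$ descends to a function on $W^0$ with coboundary $\alpha$. This function vanishes on $\bar U$, and hence everywhere, as the second coordinate of $I\alpha$ is zero. Thus $\alpha=0$.

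It follows that $\dim\ker\partial_2^*\le|\Psi|+|W^0|-|U|\le|W^0|+\epsilon$, and \eqref{E:infinite} gives $b(W)\le\epsilon$.
\end{proof}

An immersed measured complex containing $\Theta$ is \emph{reduced} if it has no isolated vertices and each of its edges outside $\Theta$ lies in at least two $2$--cells.

\begin{lemma}\label{L:reduce}
The complex in Proposition~\ref{P:fold} can be taken to be reduced.
\end{lemma}

\begin{proof}
We use two operations. The first deletes all edges outside $\Theta$ that lie in no $2$--cell. It does not increase $\dim Z_1$ and does not change $\rk\partial_2$.

For the second, consider the $2$--cells having a side that is outside $\Theta$ and lies in no other $2$--cell. Choose one such side for each, and delete these cells together with the set $S$ of chosen sides. The boundaries of the deleted cells show that the restriction map $Z_1\to\ell^2(S)$ is onto. So $\dim Z_1$ drops by exactly $|S|$, while $\rk\partial_2$ drops by at most $|S|$.

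Thus neither operation increases $b$. Alternate them indefinitely and take the intersection of the resulting complexes. Deleting cells of total measure $\delta$ changes each of $\dim Z_1$ and $\rk\partial_2$ by at most $\delta$, so the intersection still has $b\le\epsilon$. By local finiteness, each of its edges outside $\Theta$ lies in at least two $2$--cells. Finally, deleting isolated vertices does not change $b$.
\end{proof}

Let $W$ be reduced. Its \emph{horizontal graph} $\Delta$ consists of all its vertices and horizontal edges. Its \emph{middle graph} $\Delta_{\rm mid}$ has a vertex for each vertical edge of $W$ and an edge for each $2$--cell. Since $W$ is immersed, the components of these graphs embed in the trees $T_i$ and $T_{i+1/2}$, respectively. Pushing up and down gives two maps $q_\pm\colon\Delta_{\rm mid}\to\Delta$. For either sign:
\begin{itemize}
\item the preimage $q_\pm^{-1}(v)$ of a vertex embeds in one of the collapsed subtrees, so it is a finite forest, say with $c_\pm(v)\ge0$ components;
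\item $q_\pm$ is injective on the edges that it does not collapse, because a horizontal edge lies in at most one $2$--cell on each side.
\end{itemize}
Let $M_\pm$ be the set of edges of $\Delta$ that are not in the image of $q_\pm$. Since $W$ is reduced, $M_\pm\subset\Theta^1$, and every vertex of $\Delta_{\rm mid}$ has valence at least $2$. Hence $\Delta_{\rm mid}$ and its images $q_\pm(\Delta_{\rm mid})$ are unions of bi-infinite geodesics. So is $\Delta=\Theta\cup q_+(\Delta_{\rm mid})\cup q_-(\Delta_{\rm mid})$.

Call a vertex $v$ of $W$ \emph{bad} if, for one of the two signs, $c_\pm(v)\ge2$ or $v$ is an endpoint of an edge in $M_\pm$.

\begin{proposition}\label{P:bad}
There are reduced complexes $W_n$ containing $\Theta$ whose sets of bad vertices have measure tending to $0$.
\end{proposition}

\begin{proof}
Let $W$ be reduced with $b(W)\le\epsilon$. Fix a sign and drop it from the notation. Let $V$ be the set of vertices with $c(v)=0$. Counting cells gives $\chi(W)=\chi(\Delta)-\chi(\Delta_{\rm mid})$ and
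\[ \chi(\Delta_{\rm mid})=\int_{\Delta^0}c(v)\,dv-\big(|\Delta^1|-|M|\big). \]
Together with \eqref{E:chi}, this yields
\begin{equation}\label{E:count}
\epsilon\ \ge\ -\chi(W)=\int_{\{c\ge2\}}(c(v)-1)\,dv+|M|-|V|.
\end{equation}

The graph $q(\Delta_{\rm mid})$ is obtained from $\Delta$ by deleting $M$ and $V$, and both graphs have only infinite components. By \eqref{E:infinite},
\[ |M|-|V|=\dim Z_1(\Delta)-\dim Z_1(q(\Delta_{\rm mid})). \]
The right side is the rank of the restriction map $Z_1(\Delta)\to\ell^2(M)$. As $Z_1(\Theta)\subset Z_1(\Delta)$, it is at least the rank of the positive contraction $P_{\ell^2(M)}P_{Z_1(\Theta)}P_{\ell^2(M)}$, and hence at least the trace $\int_M\kappa$ of that operator. So \eqref{E:count} gives
\[ |\{c\ge2\}|+\int_M\kappa(e)\,de\le\epsilon. \]
The function $\kappa$ is positive on the finite measure set $\Theta^1$ and does not depend on $\epsilon$. Therefore $|M|\to0$ as $\epsilon\to0$, and the proposition follows.
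\end{proof}

\section{Almost invariant sets}\label{S:sets}

For a reduced complex $W$ and a segment $\gamma$, define
\[ E_W(\gamma)=\{z\in\Sigma:\text{the path }[z,\gamma]\text{ lifts to }W\}. \]
This set has finite measure, and $E_W(g\gamma)=gE_W(\gamma)$ for all $g\in G$.

\begin{lemma}\label{L:transport}
Let $\gamma,\gamma'$ be segments with $N(\gamma)\subset N(\gamma')$. There is a constant $c=c(\gamma,\gamma')$ such that, for every reduced complex $W$,
\[ m\big(E_W(\gamma)\setminus E_W(\gamma')\big)\le c\,|\{\text{bad vertices of }W\}|. \]
\end{lemma}

\begin{proof}
We first move a lift by one level. Let $\ell$ be a line and $\sigma\subset\ell_j$ a segment. Let $\hat\sigma$ be the smallest subpath of $\ell_{j\pm1/2}$ that maps onto $\sigma$, and let $\sigma^\pm\subset\ell_{j\pm1}$ be the image of $\hat\sigma$. Suppose that $[z,\sigma]$ has a lift to $W$ with no bad vertex. Then each edge of the lift comes from an edge of $\Delta_{\rm mid}$ on the chosen side. Consecutive edges obtained in this way are joined within the preimage of their common vertex, since that preimage is connected. So $[z,\hat\sigma]$ lifts to $\Delta_{\rm mid}$, and $[z,\sigma^\pm]$ lifts to $\Delta$.

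Every segment $\tau\subset\ell_{j\pm1}$ is contained in $\sigma^\pm$ for some segment $\sigma\subset\ell_j$ within a uniformly bounded distance of $\tau$. Indeed, take the preimage of $\tau$ in $\ell_{j\pm1/2}$, extend it until its first and last edges are not collapsed in $T_j$, and let $\sigma$ be its image there.

Say $\gamma\subset T_i$ and $\gamma'\subset T_{i'}$. Working backward from $\gamma'$, we find for each $\ell\in N(\gamma')$ segments $\sigma_j\subset\ell_j$, for $j$ running from $i$ to $i'$, with $\sigma_{i'}=\gamma'$ and $\sigma_{j\pm1}\subset\sigma_j^\pm$ at each step. Their vertices lie in a finite set $B\subset\widetilde X$ that does not depend on $\ell$.

Now let $z\in E_W(\gamma)$, and suppose that no bad vertex lies over $[z,B]$. Since $\Delta$ has no valence $1$ vertices, a lift of $[z,\gamma]$ extends to a lift of $[z,\ell_i]$ for some $\ell\in N(\gamma)\subset N(\gamma')$. In particular $[z,\sigma_i]$ lifts. By the first paragraph each $[z,\sigma_j]$ lifts in turn, so $z\in E_W(\gamma')$. The lemma follows with $c=\#B$.
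\end{proof}

\begin{defn}
For a segment $\gamma$, let $L_\gamma\le G$ be the subgroup generated by
\[ \{g\in G: gN(\gamma)\subset N(\gamma)\}. \]
We call $\gamma$ \emph{saturating} if $L_\gamma$ has finite index in $G$. A line is \emph{saturating} if it belongs to $N(\gamma)$ for some saturating segment $\gamma$.
\end{defn}

The set of saturating lines is open and $G$--invariant. So it makes sense to say that a component of a thick graph contains a saturating line.

\begin{theorem}\label{T:narrow}
Let $\Sigma$ be a free $G$--space of cost one. Suppose there is a thick graph $\Theta$ in which the components containing a saturating line have positive measure. Then $\Sigma$ is narrow.
\end{theorem}

\begin{proof}
There are only countably many segments. So we can find a saturating segment $\gamma$ and a segment $\gamma_0\subset T_0$ such that $N(\gamma_0)\subset N(\gamma)$ and
\[ U=\{z:[z,\gamma_0]\subset\Theta\} \]
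has positive measure. This measure is also finite. Take $W_n$ from Proposition~\ref{P:bad} and put $E_n=E_{W_n}(\gamma)$. Since $U\subset E_{W_n}(\gamma_0)$, Lemma~\ref{L:transport} gives $m(U\setminus E_n)\to0$.

If $gN(\gamma)\subset N(\gamma)$, then Lemma~\ref{L:transport} applied to $g\gamma$ and $\gamma$ gives $m(gE_n\setminus E_n)\to0$. The sets $gE_n$ and $E_n$ have the same finite measure, so $m(gE_n\sd E_n)\to0$. The elements $g$ with this last property form a subgroup, which therefore contains $L_\gamma$. If $g_1,\dots,g_s$ represent the cosets in $G/L_\gamma$, with $g_1=1$, then $U$ and the sets $g_1E_n\cup\dots\cup g_sE_n$ witness narrowness.
\end{proof}

\section{Full irreducibility}\label{S:iwip}

It remains to find saturating lines. We recall some terminology from \cite[\S3.1]{BFH2}, where lines are considered up to the action of $F$, with the quotient topology. An \emph{attracting lamination} $\Lambda^+$ of $\phi$ is the closure of a \emph{generic leaf}. This is a birecurrent nonperiodic line with an \emph{attracting neighborhood}, that is, an open neighborhood whose iterates under some positive power of $\phi$ are nested and form a neighborhood basis of the line. Each $\Lambda^+$ is paired with an attracting lamination $\Lambda^-$ of $\phi^{-1}$.

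A line is \emph{attracted} to $\Lambda^\pm$ if its iterates under $\phi^{\pm1}$ converge to a generic leaf of $\Lambda^\pm$. It is \emph{carried} by the conjugacy class $[A]$ of a finitely generated subgroup if both its ends lie in the boundary of one conjugate of $A$. These terms apply to conjugacy classes of elements through their axes.

\begin{theorem}[Handel--Mosher \cite{HM}]\label{T:HM}
Let $\Lambda^\pm$ be a pair as above. After replacing $\phi$ by a positive power, there is a finite $\phi$--invariant set $\Ana$ of conjugacy classes of proper nontrivial finitely generated subgroups of $F$ such that:
\begin{enumerate}
\item No line carried by $\Ana$ is attracted to $\Lambda^+$, and every conjugacy class not carried by $\Ana$ is attracted to $\Lambda^+$.
\item Every line not carried by $\Ana$ is attracted to $\Lambda^+$ or to $\Lambda^-$.
\item Either $\Ana$ is a free factor system, or $\Lambda^+$ is geometric, in which case every leaf of $\Lambda^+$ is dense in $\Lambda^+$.
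\item If $\phi$ is fully irreducible, then $\Ana$ is empty or consists of one class of cyclic subgroups.
\end{enumerate}
\end{theorem}

These statements are in Theorems F and H and \S1.1 of Part III of \cite{HM}, together with Proposition 2.15 of Part I.

Say that $g\in G$ \emph{contracts $N(\gamma)$ to $\ell$} if $\gamma\subset\ell_0$ and, for every segment $\gamma'\subset\ell_0$, we have $g^nN(\gamma)\subset N(\gamma')$ for all large $n$.

\begin{lemma}\label{L:contract}
If $g$ contracts $N(\gamma)$ to $\ell$, then $L_\gamma$ contains $g$ and every $h\in F$ with $h\gamma\subset\ell_0$.
\end{lemma}

\begin{proof}
For large $n$, each of $g^n$, $g^{n+1}$ and $h^{-1}g^n$ maps $N(\gamma)$ into itself.
\end{proof}

\begin{proposition}\label{P:iwip}
If $\phi$ is fully irreducible, then every line that is not the axis of an element of $F$ is saturating.
\end{proposition}

\begin{proof}
Let $\Lambda^+$ be the attracting lamination of $\phi$. We use two results of \cite{BFH1}. First, its leaves are quasiperiodic: each segment of a leaf recurs along that leaf, up to translation by $F$, with bounded gaps \cite[\S1]{BFH1}. Second, a finitely generated subgroup of $F$ that carries a leaf has finite index \cite[Proposition 2.4]{BFH1}.

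Take a train track representative of $\phi$ \cite{BH}. Some lift of a positive power of it maps an edge of the universal cover over itself, preserving orientation and extending it at both ends. The iterates of this edge exhaust a generic leaf $\ell$. The lift acts on $\partial F$ as an element $g\in G\setminus F$. By bounded cancellation, $g$ contracts $N(\gamma)$ to $\ell$ for any sufficiently large segment $\gamma\subset\ell_0$.

By quasiperiodicity there are $h_j\in F$, $j\in\Z$, with $h_0=1$, such that the segments $h_j\gamma$ lie in $\ell_0$ and run from one end of it to the other with bounded gaps. The elements $h_j^{-1}h_{j+1}$ take finitely many values, so the $h_j$ generate a finitely generated subgroup. It carries $\ell$, and therefore has finite index in $F$. By Lemma~\ref{L:contract}, $L_\gamma$ contains this subgroup and $g$. So $\gamma$ is saturating.

A line attracted to $\Lambda^+$ has a $G$--translate in $N(\gamma)$, and hence is saturating. The same argument for $\phi^{-1}$ applies to lines attracted to $\Lambda^-$. Parts (2) and (4) of Theorem~\ref{T:HM} complete the proof.
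\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:tech}]
If $\Sigma$ is not hyperfinite, Lemma~\ref{L:thick} provides a thick graph. Each of its components has at least three ends, and so contains two distinct lines with a common end. Distinct axes in a free group never share an end, so one of these lines is saturating by Proposition~\ref{P:iwip}. By Theorem~\ref{T:narrow}, $\Sigma$ is narrow.
\end{proof}

\section{Infinitely many measure equivalence classes}\label{S:infinite}

We define positive automorphisms $\phi_d$ of free groups of rank $3d$, and let $G_d$ be their mapping tori. We will use the following observation twice. If a matrix in $\mathrm{GL}_3(\Z)$ has irreducible characteristic polynomial and an eigenvalue $\lambda>1$, then all its positive powers act irreducibly on $\Q^3$. This is because $\lambda^k$ is a unit greater than $1$ in a cubic field, and so has degree $3$.

Let $\phi_1$ be the familiar automorphism $x\mapsto y$, $y\mapsto z$, $z\mapsto xy$. Its characteristic polynomial on homology is $s^3-s-1$, so it is fully irreducible. It is also atoroidal. Otherwise, by \cite[Theorem 4.1]{BH}, it would be induced by a homeomorphism of a surface with one boundary component. As the rank is odd, the surface would be nonorientable, and its boundary would give a nonzero rational homology class fixed up to sign.

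Suppose that $\phi_{d-1}$ has been defined on $A=\langle a_1,\dots,a_r\rangle$. Take three new letters $x,y,z$, called \emph{top} letters, and extend $\phi_{d-1}$ to $F=A*\langle x,y,z\rangle$ by
\[
\phi_d(x)=xzxyw,\qquad\phi_d(y)=yw,\qquad\phi_d(z)=zxyw,
\]
where $w=xx\,a_1x\,a_2x\cdots a_rx$. The image contains $A$ and $x=\phi_d(xz^{-1})$, and hence $w$, $y$ and $z$. So $\phi_d$ is an automorphism, and
\[ G_{d-1}=A\rtimes\langle t\rangle<F\rtimes\langle t\rangle=G_d. \]
We use this basis of $F$ in the constructions of \S\ref{S:complexes}. An edge labeled by a top letter is a \emph{top edge}. A line $\ell$ is carried by $[A]$ exactly when $\ell_0$ has no top edge.

\begin{lemma}\label{L:example}
For $d\ge2$, the automorphism $\phi_d$ has an attracting lamination $\Lambda^+$ such that $\Ana=\{[A]\}$ and every line attracted to $\Lambda^+$ is saturating. Moreover, $G_d$ is hyperbolic.
\end{lemma}

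\begin{proof}
Let $e\subset T_0$ be an edge labeled $x$. Lift the rose map defined by $\phi_d$ to $f\colon T_0\to T_0$ so that $e$ is the second $x$--edge of $f(e)$. There is $g\in Ft$ with $f(hv)=ghg^{-1}f(v)$ for all $h\in F$ and $v\in T_0$. The positive paths $f^n(e)$ are nested and exhaust a geodesic $\ell_0$. The line $\ell$ is birecurrent, since $f^{n+1}(e)$ contains translates of $f^n(e)$ on both sides of $f^n(e)$. The map $f$ shortens no edge and lengthens every top edge. So by bounded cancellation, $g$ contracts $N(\gamma)$ to $\ell$, where $\gamma=f^n(e)$ and $n$ is large.

The geodesic $\ell_0$ contains top edges, and it also reads the words $\phi_d^k(a_1)\in A$, whose lengths are unbounded. Hence $\ell$ is not periodic, and it is a generic leaf of an attracting lamination $\Lambda^+$. Moreover $\Lambda^+$ has a leaf carried by $[A]$, and this leaf is not dense.

Write the $x$--edges of $f(e)$ in order as $h_1e,h_2e,\dots$. The quotients $h_j^{-1}h_{j+1}$ are, up to a simultaneous conjugation,
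\[ xz,\quad xy,\quad x,\quad xa_1,\ \dots,\ xa_r. \]
So the $h_j$ generate $F$. Since $g^nh_jg^{-n}\gamma=f^n(h_je)\subset\ell_0$, Lemma~\ref{L:contract} gives $L_\gamma=G_d$. Thus every line attracted to $\Lambda^+$ is saturating.

By Theorem~\ref{T:HM}(3), $\Ana$ is a free factor system. No conjugacy class in $A$ is attracted to $\Lambda^+$, so every element of $A$ is elliptic in the corresponding free splitting. Hence $A\le A'$ for some $[A']\in\Ana$. On $H_1(F;\Q)/H_1(A;\Q)$, the characteristic polynomial of $\phi_d$ is
\[ s^3-(r+6)s^2+4s-1. \]
It is negative at $s=\pm1$, so it is irreducible and has a root greater than $1$. By the observation above, each member of $\Ana$ has zero or full image in this quotient. Since $A'$ is a proper free factor, this forces $A'=A$. It also shows that either $\Ana=\{[A]\}$, or $\Ana=\{[A],[B]\}$ with $F=A*B$.

In the second case, a power of $\phi_d$ preserves the one-edge free splitting $A*B$. Realize this splitting by a marked graph with a separating edge, and choose nontrivial $a\in A$ and $b\in B$. The class of $ab$ is attracted to $\Lambda^+$, and its iterates under that power cross the separating edge exactly twice per period. If the birecurrent line $\ell$ crossed this edge, it would therefore be periodic. So $\ell$ is carried by $[A]$ or $[B]$, contrary to Theorem~\ref{T:HM}(1). Hence $\Ana=\{[A]\}$.

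Finally, a $\phi_d$--periodic conjugacy class is not attracted to $\Lambda^+$, so it has a representative in $A$. As $A$ is a free factor, the class of this representative in $A$ is $\phi_{d-1}$--periodic. By induction $\phi_d$ is atoroidal, and $G_d$ is hyperbolic by \cite{Bri}.
\end{proof}

The next lemma is a form of the uniform attraction statement in \cite[Theorem H]{HM}.

\begin{lemma}\label{L:word}
For $d\ge2$ there are arbitrarily long reduced words $v$ such that every line that contains a top edge, and does not read $v$ in either direction, is saturating.
\end{lemma}

\begin{proof}
Let $Y$ be the set of lines that are neither saturating nor carried by $[A]$. It is $G_d$--invariant, and it is the union of the $F$--translates of the compact set of non-saturating lines through a top edge at $o$. By Lemma~\ref{L:example} and Theorem~\ref{T:HM}(2), every line in $Y$ is attracted to $\Lambda^-$.

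Let $v$ be any word read along a generic leaf of $\Lambda^-$. Choose an attracting neighborhood $V$ of that leaf, for some power $\phi_d^{-k}$, all of whose lines read $v$. The open sets $\phi_d^{jk}(V)$, $j\geq 0$, increase and cover $Y$. By compactness one of them contains $Y$, and by invariance $Y\subset V$.
\end{proof}

\begin{proposition}\label{P:relative}
Let $d\ge2$ and $H\preceq G_d$, and let $K\le H$ be nonamenable of cost one. Then $K$ is co-amenable in $H$, or $K\preceq G_{d-1}$.
\end{proposition}

\begin{proof}
Let $\Omega$ and $\Sigma=\Omega/K$ be as in Proposition~\ref{P:coupling}.

Suppose first that some thick graph $\Theta$ has a positive measure set of top edges. The cycles vanishing on all top edges then have codimension $\rho>0$ in $Z_1(\Theta)$. Choose $0<\delta<1$, and then $v$ from Lemma~\ref{L:word} of length $n$, so that
\[ \delta|\Theta^1|+(1-\delta)^{n}|\Theta^0|<\rho. \]
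A path in $\Theta$ reading $v$ is determined by its initial vertex, so such paths have measure at most $|\Theta^0|$. A Borel graph of bounded degree has a finite proper Borel coloring \cite{KST}. So we may color $\Theta^1$ with finitely many colors in such a way that each of these paths has $n$ different colors.

Select each color independently with probability $\delta$. Delete all edges with a selected color, and then one edge from each remaining path that reads $v$. The expected measure of the deleted edges is less than $\rho$, so some selection deletes measure less than $\rho$. The cycles of the remaining graph have codimension less than $\rho$ in $Z_1(\Theta)$, and hence do not all vanish on the top edges. Their supports form a thick graph that has a positive measure set of top edges and nowhere reads $v$. By Lemma~\ref{L:word} and Theorem~\ref{T:narrow}, $\Sigma$ is narrow, so $K$ is co-amenable in $H$.

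Now suppose that no thick graph has top edges. Let $\Sigma_A$ be the complement of the largest $A$--invariant subset of $\Sigma$, up to null sets, that is hyperfinite as an $A$--space. Since $t$ normalizes $A$, the set $\Sigma_A$ is $G_{d-1}$--invariant. By Lemma~\ref{L:thick}, it has positive measure and is covered by the $A$--translates of the vertex sets of countably many thick graphs.

We claim that $\Sigma_A\cap h\Sigma_A$ is null for $h\in F\setminus A$. If not, there are thick graphs $\Theta_1,\Theta_2$ and an element $h'\in AhA$ such that $U=\Theta_1^0\cap h'\Theta_2^0$ has positive measure. Add to $\Theta_1\cup\Theta_2$ the horizontal geodesic from $u$ to $h'^{-1}u$, for each $u\in U$. The resulting graph has finite measure, and each added geodesic contains a top edge. Every vertex of a thick graph is the boundary of a square summable chain in that graph: take a cycle that is nonzero on an incident edge, restrict it to that edge and the branch beyond, and rescale. Attaching such chains to the two ends of an added geodesic gives a square summable cycle that is nonzero on a top edge. This produces a thick graph with top edges, a contradiction.

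So the translates of $\Sigma_A$ by distinct cosets in $G_d/G_{d-1}=F/A$ are disjoint. Its preimage $\Omega_A\subset\Omega$ is invariant under $G_{d-1}\times K$, and $\Omega_A/G_{d-1}$ injects into the finite measure space $\Omega/G_d$. Hence $\Omega_A$ is a coupling for $K\preceq G_{d-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:infinite}]
The groups $G_d$ are hyperbolic, as shown above. By Lemma~\ref{L:subtorus}, the subgroup $G_d$ of $G_{d+1}$ is nonamenable, has cost one, and is not co-amenable. Theorem~\ref{T:coamenable} then gives $G_2\not\preceq G_1$. For $d\ge2$, Proposition~\ref{P:relative} shows that $G_{d+1}\preceq G_d$ would imply $G_d\preceq G_{d-1}$. By induction, $G_{d+1}\not\preceq G_d$ for all $d$. Finally, a measure equivalence between $G_{d'}$ and $G_d$ with $d'>d$ would restrict to a measurable embedding of $G_{d+1}$ in $G_d$.
\end{proof}

\end{document}
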